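# Class groups of algebraic models of a normal singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Srinivas and Kollár that every normal algebraic singularity has an algebraic model whose class group is generated by the canonical class, together with its version for pairs. We then determine all subgroups that occur as class groups of models, answering a more general question of Srinivas. The results hold in every dimension, for non-isolated singularities, and over any uncountable algebraically closed field.

## 1. Introduction

Throughout, $k$ is an uncountable algebraically closed field, for example $\mathbb C$. Varieties are integral, and all maps are $k$-linear. A local ring is *geometric* if it is the local ring of a closed point on a variety.

If $A$ is a normal geometric local ring, then $\operatorname{Cl}A\to\operatorname{Cl}\widehat A$ is injective. Its image contains the canonical class, but it depends on $A$ and not only on $\widehat A$. Fixing the completion, Srinivas [Sr, §3] asked:

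1. Can $A$ be chosen so that $\operatorname{Cl}A$ is generated by the canonical class? In particular, is every normal Gorenstein singularity formally isomorphic to a factorial one?
2. Which subgroups of the class group of the completion occur as $\operatorname{Cl}A$?

The first question goes back to [PS]. Kollár [Ko2, Conjecture 6] states it as a conjecture for pairs: given finitely many divisors $D_i$, there should be a model of the pair whose class group is generated by the canonical class and the $D_i$.

**Previous results.** Over $\mathbb C$, the first question was answered positively for:

- isolated complete intersections, by Parameswaran and Srinivas [PS];
- normal surfaces, by Parameswaran and van Straten [PvS];
- normal hypersurfaces, and normal complete intersections of dimension at least 3, by Brevik and Nollet [BN2, BN3].

Heitmann [He] characterized the completions of factorial rings, but his rings are generally not geometric.

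On the second question, Brevik and Nollet treated rational double points [BN2] and certain cones [BN4]. For a hypersurface, or a complete intersection of dimension at least 3, they also realized every finitely generated subgroup of the class group of a given model [BN4]. They conjectured that, for complete intersections, every finitely generated subgroup of $\operatorname{Cl}\widehat A$ occurs [BN4, Conjecture 1.6].

**New results.** A rational map $a$ from a normal scheme $X$ to a smooth projective variety $B$ is defined in codimension one. It therefore induces $a^*:\operatorname{Pic}B\to\operatorname{Cl}X$.

**Theorem A.** *Let $x$ be a closed point of a normal variety $X$ of dimension $n\ge2$. Let $D_1,\dots,D_r$ ($r\geq 0$) be reduced divisors, no two with a common component. Let $a:X\dashrightarrow B$ be a rational map to a smooth projective variety. Let $G\subset\operatorname{Cl}\mathcal O_{X,x}$ be generated by $K_X$, the $D_i$ and $a^*\operatorname{Pic}B$.*

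*Then there are a normal projective variety $Y$, divisors $D_i^Y$ on $Y$, and étale maps of pointed varieties*
$$(X,x)\xleftarrow{\ \pi\ }(W,w)\xrightarrow{\ \psi\ }(Y,y)$$
*such that $\pi^*D_i=\psi^*D_i^Y$ for all $i$, and $\psi^*\operatorname{Cl}\mathcal O_{Y,y}=\pi^*G$ in $\operatorname{Cl}\mathcal O_{W,w}$.*

Taking $B$ to be a point proves the Srinivas–Kollár conjecture over $k$.

**Corollary B.** *The germ $(X,D_1,\dots,D_r,x)$ is formally isomorphic to a germ $(Y,D_1^Y,\dots,D_r^Y,y)$ for which $\operatorname{Cl}\mathcal O_{Y,y}$ is generated by $K_Y$ and the $D_i^Y$. In particular, $\widehat{\mathcal O}_{X,x}$ is the completion of a geometric unique factorization domain if and only if $K_X$ is Cartier at $x$.*

To answer the second question, let $R$ be the henselization of $\mathcal O_{X,x}$. A *model* of $R$ is a geometric local subring $A\subset R$ whose henselization is $R$.

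**Theorem C.** *A subgroup $H\subset\operatorname{Cl}R$ is the class group of a model if and only if:*

1. *$H$ contains the canonical class; and*
2. *there are an abelian variety $B$, possibly zero, and a rational map $a:\operatorname{Spec}R\dashrightarrow B$ such that $a^*\operatorname{Pic}B\subset H$ and $H/a^*\operatorname{Pic}B$ is finitely generated.*

*The subgroups of $\operatorname{Cl}\widehat R$ that come from geometric rings with completion $\widehat R$ are exactly the images of these subgroups under automorphisms of $\widehat R$.*

**Corollary D.** *If the singularity is isolated, every finitely generated subgroup of $\operatorname{Cl}\widehat R$ containing the canonical class is the class group of a model.*

Thus the Brevik–Nollet conjecture holds for isolated singularities. Proposition 5.1 shows that it fails for a non-isolated hypersurface singularity.

We use the following Noether–Lefschetz theorem.

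**Theorem E.** *Let $M\subset\mathbb P^N$ be a normal projective variety of dimension at least 3. For $d\gg0$ and very general $Y\in|\mathcal O_M(d)|$, the restriction $\operatorname{Cl}M\to\operatorname{Cl}Y$ is bijective.*

In characteristic zero this is due to Ravindra and Srinivas [RS1, RS2]. In any characteristic, Ji [Ji, Theorem 1.1] proved it for $\dim M\ge4$. For $\dim M=3$ she proved that the map is injective with torsion cokernel. We remove the torsion in §6. That section is needed only for surface singularities in positive characteristic.

**Method.** The main idea comes from the Noether–Lefschetz theorem with base locus of Brevik and Nollet [BN1]. One imposes a possibly non-reduced base locus on a linear system and blows it up. A very general member then carries only the ambient classes and the classes coming from the base locus.

We apply this to equations that cut out $X$ only on an open set $\{h\ne0\}$. We choose $h$ so that every component of its divisor has class in $G$. After blowing up a sufficiently thick base locus and normalizing, we obtain a variety that is étale locally $X\times\mathbb A^c$ and has local class group $G$ (§3). Very general hypersurface sections then remove the smooth factor (§4).

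## 2. Two lemmas

An open subset is *big* if its complement has codimension at least two. The class group of a normal variety is the Picard group of any big smooth open subset.

We use Bertini's theorems in the following forms, valid in all characteristics ([Jo, Théorème 6.3], [FOV, §3.4]).

- A general hyperplane section of a quasi-projective variety of dimension at least two is integral. It is normal if the variety is normal.
- The preimage of a general hyperplane under an unramified map from a smooth variety is smooth.

**Lemma 2.1.** *Let $X$ be a normal affine variety of dimension at least two, and let $\mathcal F$ be a finite set of prime divisors.*

(a) *Let $D$ be a reduced divisor with no component in $\mathcal F$, and let $Z$ be closed of codimension at least two. There is $g\in\mathcal O(X)$ vanishing on $Z$ with $\operatorname{div}g=D+D'$, where $D'$ is prime, is not in $\mathcal F$, and is not a component of $D$.*

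(b) *Every class in $\operatorname{Cl}X$ contains a prime divisor not in $\mathcal F$.*

(c) *Let $\mathcal V$ be a nonzero vector bundle on a big smooth open subset. There are a smaller big open subset $X^\circ$ and a prime divisor $E\notin\mathcal F$ of class $\det\mathcal V$ such that $\mathcal V$ is free on every affine open subset of $X^\circ\setminus E$.*

*Proof.* (a) Take generators of the radical ideal of $D\cup Z$, together with their products with the coordinates of $X$. They span a linear system that defines an immersion of $X\setminus(D\cup Z)$. A general member vanishes to order one along $D$ and does not vanish on any member of $\mathcal F$. Its remaining zero divisor is prime by Bertini.

(b) Every line bundle on the quasi-affine variety $X^{\rm sm}$ is very ample. Apply Bertini.

(c) The bundle $\mathcal V$ is globally generated, of rank $\rho$ say. By a dimension count, $\rho-1$ general sections are independent on a big open subset $X^\circ$. There the quotient by these sections is $\det\mathcal V$. Choose $E$ by (b). Off $E$, the bundle is an extension of free bundles, and this extension splits on affine open subsets. ∎

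The next lemma says that sufficiently close maps induce the same pullback on all of $\operatorname{Pic}B$. It uses the standard fact that close idempotents are conjugate.

**Lemma 2.2.** *Let $B$ be smooth and projective, $B^\circ\subset B$ an affine open subset, $\{b_l\}$ a finite set of generators of $\mathcal O(B^\circ)$, and $\nu\ge0$. There is an integer $e_0$ with the following property.*

*Let $\Lambda$ be a normal noetherian local $k$-domain, and let $h\ne0$ lie in its maximal ideal. Let $a_0,a_1:\operatorname{Spec}\Lambda[1/h]\to B^\circ$ satisfy*
$$h^\nu a_0^*b_l\in\Lambda,\qquad a_1^*b_l-a_0^*b_l\in h^{e_0}\Lambda\qquad\text{for all }l.$$
*Then $a_0^*=a_1^*$ as maps $\operatorname{Pic}B\to\operatorname{Cl}\Lambda$.*

*Proof.* Let $L$ be a line bundle on $B$ generated by sections $s_1,\dots,s_m$. Choose $\lambda_j\in H^0(B^\circ,L^{-1})$ with $\sum\lambda_js_j=1$. The matrix $p=(s_i\lambda_j)$ over $\mathcal O(B^\circ)$ is idempotent, and its image is the subbundle $L^{-1}\subset\mathcal O^m$.

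There is an integer $\delta$ such that $\operatorname{Pic}B$ is generated by bundles admitting such a matrix with entries of degree at most $\delta$ in the $b_l$. To see this, cover $\operatorname{Pic}^0(B)_{\rm red}$ by finitely many affine open sets $T$. Twist the Poincaré bundle by a very ample bundle from $B$, so that it is globally generated on each $B\times T$. The construction above gives a matrix over $\mathcal O(B^\circ)\otimes\mathcal O(T)$, whose specializations have bounded degree. Since the Néron–Severi group is finitely generated, only finitely many further very ample bundles are needed.

Put $e_0=2\nu\delta+1$. Let $L$ be one of these generators, and put $p_j=a_j^*p$. The entries of $p_0$ lie in $h^{-\nu\delta}\Lambda$, and those of $p_1-p_0$ lie in $h^{e_0-\nu\delta}\Lambda$. Hence
$$u=p_1p_0+(1-p_1)(1-p_0)=1+(p_1-p_0)(2p_0-1)$$
has entries in $\Lambda$ and is congruent to $1$ modulo $h$. So $u\in\mathrm{GL}_m(\Lambda)$, and $up_0=p_1u$.

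Let $\ell_j\subset(\operatorname{Frac}\Lambda)^m$ be the image of $p_j$. Then $u$ carries $\Lambda^m\cap\ell_0$ isomorphically onto $\Lambda^m\cap\ell_1$. The module $\Lambda^m\cap\ell_j$ is reflexive, and it agrees with $a_j^*L^{-1}$ on the big open set where $a_j$ extends to a morphism to $B$. Thus $a_0^*L=a_1^*L$ in $\operatorname{Cl}\Lambda$. ∎

## 3. A model up to a smooth factor

Keep the notation of Theorem A. We may assume that $X$ is affine.

**Definition.** A *chart* consists of a normal quasi-projective variety $M$, divisors $D_i^M$ on $M$, a variety $W$, a smooth map $\pi:W\to X$ and an étale map $\psi:W\to M$, such that:

- (i) $\pi^{-1}(x)\neq\emptyset$;
- (ii) $\psi^*D_i^M=\pi^*D_i$ for all $i$;
- (iii) $\psi^*\operatorname{Cl}M=\pi^*G$ in $\operatorname{Cl}\mathcal O_{W,w}$, for every closed point $w\in\pi^{-1}(x)$.

**Proposition 3.1.** *A chart exists.*

The proof occupies the rest of this section.

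### Step 1. Choice of $h$

Replace $B$ by $B\times\mathbb P^{N_0}$, using an embedding $X\subset\mathbb A^{N_0}$ as the second component of $a$. This does not change $G$. Now $a$ is an immersion on a big smooth open subset $X^\circ$, which we shall shrink while keeping it big.

Call a prime divisor *admissible* if its class at $x$ lies in $G$ and it is not a component of any $D_i$. By Lemma 2.1(a), choose $v_1,\dots,v_r\in\mathcal O(X)$ with
$$\operatorname{div}v_i=D_i+D_i',$$
where the $D_i'$ are distinct and admissible. Let $v_0$ be a general affine-linear function, and put $v=v_0v_1\cdots v_r$.

The divisor of $v$ is reduced, so $dv$ is generically nonzero along each of its components. At a smooth point where $v_1\cdots v_r\ne0$, the equation $dv=0$ imposes $n\geq 2$ independent linear conditions on $v_0$. So we may assume that $dv$ vanishes nowhere on $X^\circ$.

Apply Lemma 2.1(c) to $\Omega_{X^\circ}/\mathcal O\,dv$ and to $a^*\Omega_B$. Their determinants have classes in $G$, so we obtain admissible divisors $E_1,E_2$. Let $\Theta$ be a general hyperplane section of $B$, and put $B^\circ=B\setminus\Theta$. By Bertini, the closure $E_3$ of $X^\circ\cap a^{-1}(\Theta)$ is an admissible prime divisor.

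By Lemma 2.1(a), choose $h\in\mathcal O(X)$ vanishing at $x$ and on $X\setminus X^\circ$, whose divisor is the reduced union of the $D_i'$, the $E_j$, and one further prime divisor that is not a component of any $D_i$. This last divisor is admissible because $\operatorname{div}h$ is principal.

Put $U=X\setminus V(h)$. We have arranged that:

- every component of $\operatorname{div}h$ is admissible;
- $U$ is smooth and affine, and $a(U)\subset B^\circ$;
- $a^*\Omega_B|_U$ is free, and $\Omega_U$ has a basis beginning with $dv$.

### Step 2. An étale tubular neighborhood

Combine $a$ with a closed embedding of $U$ in an affine space to get a closed embedding
$$\iota:U\hookrightarrow P=B^\circ\times\mathbb A^N,$$
with ideal $I$. The module $I/I^2\oplus\Omega_U\cong\iota^*\Omega_P$ is free. After adding $n$ coordinates that vanish on $U$, we may therefore assume that $I/I^2$ is free. (A similar device is used in [El].) Choose $f_1,\dots,f_c\in I$ giving a basis of $I/I^2$. Thus $\dim P=n+c$.

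Lift $h$ and the $v_i$ to functions $\eta$ and $\tilde v_i$ on $P$. Choose a finite set $\mathcal B_0\subset\mathcal O(P)$ containing these lifts, such that
$$\iota^*k[\mathcal B_0]=\mathcal O(X),\qquad k[\mathcal B_0][1/\eta]=\mathcal O(P)[1/\eta].\tag{1}$$
For this, include lifts of generators of $\mathcal O(X)$, and generators of $\mathcal O(P)$ multiplied by a large power of $\eta$. Enlarge $\mathcal B_0$ to a generating set $b_1,\dots,b_q$ of $\mathcal O(P)$ that includes generators of $\mathcal O(B^\circ)$. Put $\beta_l=\iota^*b_l\in\mathcal O(U)$.

Let $\Delta\subset U\times P$ be the graph of $\iota$. For $b\in\mathcal O(P)$, the function $\iota^*b\otimes1-1\otimes b$ vanishes on $\Delta$ and has differential $d\iota^*b$ in the $U$-direction. Taking $\mathcal O(U)$-linear combinations, choose $g_1,\dots,g_n$ vanishing on $\Delta$ whose differentials in the $U$-direction form a basis of $\Omega_U$ along $\Delta$. We may take
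$$g_1=v\otimes1-1\otimes\tilde v_0\cdots\tilde v_r.\tag{2}$$

Let $Z=V(g_1,\dots,g_n)\subset U\times P$. By the Jacobian criterion, $Z\to P$ is étale along $\Delta$. The map
$$(\mathrm{pr}_U,f):Z\to U\times\mathbb A^c$$
is also étale along $\Delta$. Indeed, it identifies $\Delta$ with $U\times0$ and induces an isomorphism on their normal bundles.

Embed $Z$ as a closed subscheme of $U\times\mathbb A^c\times\mathbb A^q$, using the coordinates $s_j=f_j$ and $\xi_l=b_l-\beta_l$. Then $\Delta$ is the zero section. Since $Z\to U\times\mathbb A^c$ is unramified along $\Delta$, the $\xi$-linear parts of the equations of $Z$ span $\bigoplus_l\mathcal O(U)\xi_l$. So $Z$ satisfies equations
$$\xi_l=Q_l(s,\xi),\qquad Q_l\in(s)+(\xi)^2\subset\mathcal O(U)[s,\xi]\qquad(1\le l\le q).\tag{3}$$
Let $Z'\supset Z$ be the scheme defined by (3). It too is étale over $U\times\mathbb A^c$ along $\Delta$. Hence $Z=Z'$ near $\Delta$.

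### Step 3. Extension across $h=0$

We now rescale, as in the proof of Eisenstein's theorem on algebraic power series. Choose $\nu$ with $h^\nu\beta_l\in\mathcal O(X)$ for all $l$, and let $e_0$ be given by Lemma 2.2. Fix $e\ge\max(2,e_0)$ such that every $h^eQ_l$ has coefficients in $\mathcal O(X)$.

Substituting $s=h^{2e}t$ and $\xi=h^e\zeta$ in (3) gives
$$\zeta_l=h^{-e}Q_l(h^{2e}t,h^e\zeta).\tag{4}$$
Each monomial of $Q_l$ is multiplied by at least $h^e$. So the right side of (4) lies in the ideal $(t)+(\zeta)^2$ of $\mathcal O(X)[t,\zeta]$. Thus (4) defines a subscheme of $X\times\mathbb A^c\times\mathbb A^q$ that contains the zero section and is étale over $X\times\mathbb A^c$ along it.

Let $W$ be a connected open neighborhood of $w_0=(x,0,0)$ in this subscheme, étale over $X\times\mathbb A^c$. Then $W$ is a normal variety, the projection $\pi:W\to X$ is smooth, and $K_W\sim\pi^*K_X$. We regard functions on $X$ as functions on $W$. We shall shrink $W$ around $w_0$ several times.

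The open set $W_h=W\setminus V(h)$ is an integral open subscheme of $Z'$ that meets $\Delta$. The closed subscheme $Z$ contains a nonempty open part of it, hence all of it. We obtain a dominant map $\Phi:W_h\to P$ with
$$\Phi^*b_l=\beta_l+h^e\zeta_l,\qquad \Phi^*f_j=h^{2e}t_j.\tag{5}$$
In particular, $\Phi^*\eta=hu$ with $u\in\mathcal O(W)$ and $u(w_0)=1$. Shrink $W$ so that $u$ is a unit.

### Step 4. Blowing up the base locus

Let $M$ be the normalization of the spectrum of
$$k\bigl[\mathcal B_0,\ f_1/\eta^{2e},\dots,f_c/\eta^{2e}\bigr]\subset\mathcal O(P)[1/\eta].$$
By (1),
$$M\setminus V(\eta)=P\setminus V(\eta).\tag{6}$$

By (1) and (5), $\Phi^*$ sends $\mathcal B_0$ into $\mathcal O(W)$, and it sends $f_j/\eta^{2e}$ to $u^{-2e}t_j$. Since $W$ is normal, $\Phi$ extends to a dominant morphism $\psi:W\to M$.

We claim that $\psi$ is étale at $w_0$. The maximal ideal $\mathfrak m_{w_0}$ is generated by the $t_j$ and by the $\beta_l-\beta_l(x)$ with $b_l\in\mathcal B_0$. Also $h^e\zeta_l\in\mathfrak m_{w_0}^2$. So (5) shows that $\psi^*$ is surjective on cotangent spaces. Hence
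$$\widehat{\mathcal O}_{M,\psi(w_0)}\longrightarrow\widehat{\mathcal O}_{W,w_0}$$
is surjective. The source is a domain because $M$ is normal, and both rings have dimension $n+c$. The map is therefore an isomorphism, which proves the claim. Shrink $W$ so that $\psi$ is étale.

### Step 5. The divisors

Let $\Gamma\subset X$ be a prime divisor through $x$. The map $W\to X\times\mathbb A^c$ is étale and has a section over $X\times0$ near $w_0$. So the $(t)$-adic completion of the local ring of $\pi^{-1}(\Gamma)$ at $w_0$ is the domain $\mathcal O_{\Gamma,x}[[t]]$. Hence exactly one component of $\pi^{-1}(\Gamma)$ passes through $w_0$.

Remove from $W$ the components of $V(hv)$ that miss $w_0$. Then:

$(*)$ *The prime components of $V(hv)\subset W$ are the divisors $\pi^*\Gamma$, where $\Gamma$ runs through the components of $V(hv)\subset X$ that contain $x$.*

*Condition (ii).* The functions $\Phi^*\tilde v_i$ are regular on $W$ and restrict to $v_i$ on the zero section. By (2), their product is $v$.

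Let $\Gamma\ni x$ be a component of the reduced divisor $\operatorname{div}v$. By $(*)$, exactly one $\Phi^*\tilde v_i$ vanishes along $\pi^*\Gamma$, and it vanishes to order one. Restricting to the zero section shows that the corresponding $v_i$ vanishes on $\Gamma$. Therefore
$$\operatorname{div}\Phi^*\tilde v_i=\pi^*(D_i+D_i')\qquad(1\le i\le r).$$

Let $D_i^M$ be the closure in $M$ of the divisor of $\tilde v_i$ on $M\setminus V(\eta)$. Its pullback to $W$ is the part of $\pi^*(D_i+D_i')$ not contained in $V(h)$. This part is $\pi^*D_i$.

*Condition (iii).* Let $\mu:M\dashrightarrow B$ be the rational map given by (6). The map $\operatorname{Pic}B\to\operatorname{Pic}(P\setminus V(\eta))$ is surjective, since $P\setminus V(\eta)$ is open in $B\times\mathbb A^N$. So $\operatorname{Cl}M$ is generated by $\mu^*\operatorname{Pic}B$ and the components of $V(\eta)$.

Fix a closed point $w\in\pi^{-1}(x)$, and work in $\operatorname{Cl}\mathcal O_{W,w}$. A component of $V(\eta)$ pulls back to a divisor supported on $V(h)$. By $(*)$ and admissibility, its class lies in $\pi^*G$.

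By (5), Lemma 2.2 applies to $\Lambda=\mathcal O_{W,w}$, $a_0=a\pi$ and $a_1=\mu\psi$. It gives
$$\psi^*\mu^*L=\pi^*a^*L\qquad\text{for all }L\in\operatorname{Pic}B.\tag{7}$$
Hence $\psi^*\operatorname{Cl}M\subset\pi^*G$. The reverse inclusion follows from (7), from (ii), and from $\psi^*K_M\sim K_W\sim\pi^*K_X$.

Condition (i) holds because $\pi(w_0)=x$. This proves Proposition 3.1. ∎

## 4. Proofs of Theorem A and Corollary B

Take a chart with $m=\dim M$ minimal. Replace $M$ by a normal projective compactification, and the $D_i^M$ by their closures. This preserves (i)–(iii). We show that $m=n$.

Suppose that $m>n$, so that $m\ge3$. The fiber $S=\pi^{-1}(x)$ is smooth of dimension $m-n>0$, and $\psi|_S$ is unramified. By Theorem E and Bertini, a very general hypersurface section $Y\subset M$ of large degree has the following properties:

- $Y$ is a normal variety, $Y\cap M^{\rm sm}$ is smooth and big in $Y$, and $Y$ is not a component of any $D_i^M$;
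- $\operatorname{Cl}M\to\operatorname{Cl}Y$ is surjective;
- $\psi^{-1}(Y)\cap S$ is a nonempty smooth divisor in $S$.

By the last property and the Jacobian criterion, $\psi^{-1}(Y)\to X$ is smooth at its points over $x$. Let $W'\subset\psi^{-1}(Y)$ be a connected open neighborhood of one such point, smooth over $X$. We have a smooth map $\pi':W'\to X$ and an étale map $\psi':W'\to Y$.

Since $\pi$ and $\pi'$ are smooth, the smooth locus of $W'$ is $W'\cap W^{\rm sm}$. Restricting Cartier divisors on smooth loci shows that $D_i^Y=D_i^M|_Y$ satisfies (ii).

For a closed point $w\in W'$ over $x$, restricting line bundles on regular loci gives a homomorphism
$$\operatorname{Cl}\mathcal O_{W,w}\to\operatorname{Cl}\mathcal O_{W',w}.$$
It sends $\pi^*G$ onto $\pi'^*G$. It sends $\psi^*\operatorname{Cl}M$ onto $\psi'^*\operatorname{Cl}Y$, because $\operatorname{Cl}M\to\operatorname{Cl}Y$ is surjective. So (iii) holds as well. We have found a chart of dimension $m-1$, a contradiction.

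Thus $m=n$, and $\pi$ is étale. Take $Y=M$, any $w\in\pi^{-1}(x)$, and $y=\psi(w)$. Since $\operatorname{Cl}Y\to\operatorname{Cl}\mathcal O_{Y,y}$ is surjective, Theorem A follows. ∎

For Corollary B, take $B$ to be a point. The étale maps identify the completed germs and their canonical classes, and $\psi^*$ is injective on $\operatorname{Cl}\mathcal O_{Y,y}$. This gives the first statement. With $r=0$, it gives a factorial model whenever $K_X$ is Cartier at $x$. Conversely, a geometric factorial ring has a free canonical module, and canonical modules commute with completion. ∎

## 5. The subgroups that occur

*Proof of Theorem C.* Let $A$ be a model. Write $A=\mathcal O_{Y,y}$ with $Y$ normal and projective, and let $a:Y\dashrightarrow B$ be the universal rational map to an abelian variety. By the classical theory of the Picard variety and the theorem of the base, $\operatorname{Cl}Y/a^*\operatorname{Pic}^0B$ is finitely generated (see [Ko1, Theorem 17]). Since $\operatorname{Cl}A$ is a quotient of $\operatorname{Cl}Y$, it satisfies conditions 1 and 2.

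Conversely, let $H$ satisfy both conditions. Write
$$H=a^*\operatorname{Pic}B+\langle\gamma_1,\dots,\gamma_r\rangle.$$
After replacing $X$ by an affine étale neighborhood of $x$, the map $a$ and the classes $\gamma_i$ are defined on $X$. By Lemma 2.1(b), represent the $\gamma_i$ by distinct prime divisors $D_i$. Theorem A then gives a model with class group $H$.

Finally, let $A$ be geometric with $\widehat A=\widehat R$. By Artin [Ar, Corollary 2.6], geometric local rings with isomorphic completions have isomorphic henselizations. Completing an isomorphism $A^h\cong R$ gives an automorphism of $\widehat R$ that carries $A$ to a model of $R$. Conversely, the image of a model under an automorphism of $\widehat R$ is a geometric ring with completion $\widehat R$. ∎

*Proof of Corollary D.* By Elkik [El, Théorème 3], a finite $\widehat R$-module that is locally free on the punctured spectrum is the completion of a finite $R$-module. For an isolated singularity this applies to every reflexive module of rank one. Reflexivity and rank descend by faithful flatness, so $\operatorname{Cl}R=\operatorname{Cl}\widehat R$. Apply Theorem C with $B=0$. ∎

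Following [BN4], call a class in $\operatorname{Cl}\widehat R$ *geometric* if it comes from some geometric ring with completion $\widehat R$. Brevik and Nollet ask whether every class is geometric, and whether the geometric classes form a subgroup [BN4, Question 1.5]. Both answers are negative, so their conjecture fails for non-isolated singularities.

**Proposition 5.1.** *For $\widehat R=\mathbb C[[x,y,z,t]]/(x^4+y^4-z^4)$, there are two geometric classes whose sum is not geometric.*

*Proof.* Let $C\subset\mathbb P^2$ be the quartic $x^4+y^4=z^4$. Put $u_1=t$ and $u_2=\exp(t)-1$. These are algebraically independent uniformizers of $\mathbb C[[t]]$. Put $v_i=(1-u_i^4)^{1/4}$, and set
$$p_i=(u_i:v_i:1)\in C(\mathbb C[[t]]),\qquad \Gamma_i=V(x-u_iz,\ y-v_iz).$$
The divisor $\Gamma_i$ is defined over a localization of $\mathbb C[x,y,z,u_i,v_i]\subset\widehat R$ whose completion is $\widehat R$. So its class is geometric.

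Suppose that $[\Gamma_1+\Gamma_2]$ comes from a geometric ring $A$ with completion $\widehat R$. The singular locus of $\widehat R$ has ideal $\mathfrak P=(x,y,z)$. Since $A$ is excellent, $\mathfrak p=\mathfrak P\cap A$ is the ideal of its singular locus, and $\mathfrak p\widehat R=\mathfrak P$. Thus $K=\operatorname{Frac}(A/\mathfrak p)\subset\mathbb C((t))$ has transcendence degree one over $\mathbb C$.

Blow up the closed point of $\operatorname{Spec}A_{\mathfrak p}$. After the faithfully flat base change to $\widehat R_{\mathfrak P}$, this blow-up is regular with exceptional curve $C_{\mathbb C((t))}$. So the blow-up is itself regular, and its exceptional curve $E/K$ comes with an isomorphism
$$E_{\mathbb C((t))}\cong C_{\mathbb C((t))}.\tag{8}$$

Extend the given class to a line bundle on the blow-up. After twisting by a multiple of $E$, its base change is the bundle of the strict transform of $\Gamma_1+\Gamma_2$. Hence $\mathcal O(p_1+p_2)$ descends to $E$. Since $C$ is not hyperelliptic, this bundle has $h^0=1$. So the divisor $p_1+p_2$ descends to $E$, and the $p_i$ are $\overline K$-points of $E$.

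Since $C$ has genus 3, the scheme $\operatorname{Isom}_K(E,C_K)$ is finite. So (8) is defined over $\overline K$, and $p_1,p_2\in C(\overline K)$. Then $u_1,u_2\in\overline K$, contradicting their algebraic independence. ∎

## 6. Theorem E for threefolds in characteristic $p$

Let $\dim M=3$ and $\operatorname{char}k=p>0$. Write $M^\circ$ for the smooth locus and $\Sigma=M\setminus M^\circ$. A general $Y=V(F)\in|\mathcal O_M(d)|$ is normal, and $Y^\circ=Y\cap M^\circ$ is smooth with finite complement in $Y$. So $\operatorname{Cl}M=\operatorname{Pic}M^\circ$ and $\operatorname{Cl}Y=\operatorname{Pic}Y^\circ$. Vector bundles on $M^\circ$ have finite-dimensional spaces of sections.

By Ji's theorem, the restriction map is injective with torsion cokernel for $d\ge6$ and very general $Y$. It remains to prove the following for every prime $\ell$:

$(\dagger)$ *If $L\in\operatorname{Pic}M^\circ$ and $D\in\operatorname{Pic}Y^\circ$ satisfy $D^{\otimes\ell}\cong L|_{Y^\circ}$, then $D$ extends to $M^\circ$.*

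### The case $\ell\ne p$

Let $j:M^\circ\to M$ be the inclusion. Apply smooth base change and Deligne's generic base change [De, Théorème 1.9] to the universal hypersurface. For general $Y$, they identify $(Rj_*\mu_\ell)|_Y$ with the derived direct image of $\mu_\ell$ from $Y^\circ$.

The group $H^i_c(M\setminus Y,Rj_*\mu_\ell)$ is dual to $H^{6-i}(M\setminus Y,j_!\mathbb Z/\ell)$. The latter vanishes for $i\le2$, by Artin's vanishing theorem on the affine threefold $M\setminus Y$. So
$$H^i(M^\circ,\mu_\ell)\to H^i(Y^\circ,\mu_\ell)$$
is bijective for $i=1$ and injective for $i=2$.

By the Kummer sequence, injectivity gives $L=L'^{\otimes\ell}$ for some $L'$. Bijectivity shows that the $\ell$-torsion bundle $D\otimes L'^{-1}|_{Y^\circ}$ extends. This proves $(\dagger)$.

### The case $\ell=p$

We shall extend the canonical connection on $D^{\otimes p}$ and then apply Cartier descent.

**Lemma 6.1.** *Let $T\subset M^\circ$ be a closed subvariety of dimension at least two. Let $V$ be a finite-dimensional space of sections of a vector bundle $\mathcal V$ on $T$. For $z\in T$ and each plane $\Pi\subset T_zM$, let $N(z,\Pi)$ be a subspace of the fiber $\mathcal V(z)$. Assume that these subspaces form a subbundle over the variety of pairs $(z,\Pi)$, and that $\bigcap_\Pi N(z,\Pi)=0$ for each $z$.*

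*Then, for $d\gg0$ and general $Y$, no nonzero $\beta\in V$ satisfies $\beta(z)\in N(z,T_zY)$ for all $z\in T\cap Y$.*

*Proof.* By successively reducing the kernel, choose distinct points $z_1,\dots,z_s$ and planes $\Pi_i$ such that
$$V\to\bigoplus_i\mathcal V(z_i)/N(z_i,\Pi_i)$$
is injective.

For $d\ge2s$, consider the tuples $(F,z_1',\dots,z_s')$ in which the $z_i'\in T$ are distinct zeros of $F$. They form a vector bundle over an open subset of $T^s$, hence an irreducible variety. This variety dominates the space of equations $F$.

Require that $Y$ be smooth at the $z_i'$, and that the analogous map for the planes $T_{z_i'}Y$ be injective. This condition is open. It is nonempty because first-order jets at $s$ points can be prescribed. So a general $F$ occurs in a tuple satisfying it. ∎

**Lemma 6.2.** *Fix $L\in\operatorname{Pic}M^\circ$. For $d\gg0$ and general $Y$, every connection on $L|_{Y^\circ}$ is the restriction of a connection on $L$.*

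*Proof.* Let $0\to\Omega_{M^\circ}\to\mathcal E\to\mathcal O\to0$ be the Atiyah extension of $L$. Connections on $L$ are the sections of $\mathcal E$ that map to $1$. Extend $\mathcal E$ to a reflexive sheaf on $M$, and put
$$\mathcal Q=\operatorname{coker}\bigl(dF:\mathcal O_Y(-d)\hookrightarrow\mathcal E|_Y\bigr).$$
Connections on $L|_{Y^\circ}$ are the sections of $\mathcal Q$ over $Y^\circ$ that map to $1$. Since $H^0(M^\circ,\mathcal O)=k$, it suffices to lift each $\sigma\in H^0(Y^\circ,\mathcal Q)$ to $H^0(M^\circ,\mathcal E)$.

*A bound independent of $d$.* Let $J_F\subset\mathcal O_M$ be the ideal generated locally by $F$ and the functions $\theta(dF)$, for $\theta\in\mathcal E^\vee$. For general $F$, its zero set lies in the finite set $Y\cap\Sigma$. Fix a general linear form $F_1$, and let $q$ be the length of $\mathcal O_M/J_{F_1}$. We claim that $I_\Sigma^q\subset J_F$ for general $F$ of any degree.

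Let $\Sigma'$ be a curve component of $\Sigma$. The pairs $(z,F)$ with $z\in\Sigma'$ and $F(z)=0$ form an irreducible variety of the same dimension as the space of equations. The condition
$$\operatorname{length}\mathcal O_{M,z}/(J_F+\mathfrak m_z^{q+1})\le q$$
is open on this variety. It holds for $F=F_1F_2$ when $F_1(z)=0$ and $F_2(z)\ne0$. So for general $F$ it holds at every point of $Y\cap\Sigma'$. By Nakayama's lemma it implies $\mathfrak m_z^q\subset J_{F,z}$. A general $Y$ misses the isolated points of $\Sigma$, so the claim follows.

By Bertini, fix $e>0$ and $g\in H^0(M,I_\Sigma^q(e))$ whose zero scheme $T\subset M^\circ$ is an integral surface. These choices do not depend on $d$.

*Extending $g\sigma$ over $Y$.* A reflexive sheaf on a normal threefold is Cohen–Macaulay outside a finite set. Choose $Y$ to miss these sets for $\mathcal E$ and $\mathcal O_M$. Then $\mathcal E|_Y$ has depth two at every closed point.

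Near $z\in Y\cap\Sigma$, trivialize the twists and use the claim to write $g|_Y=\theta(dF)$. The endomorphism
$$\alpha\mapsto g\alpha-\theta(\alpha)\,dF$$
of $\mathcal E|_Y$ kills $dF$. It therefore induces a map $\mathcal Q\to\mathcal E|_Y$ lifting multiplication by $g$ on $\mathcal Q$. The image of $\sigma$ under this map extends across $z$, by the depth condition. Hence $g\sigma$ extends to a section of $\mathcal Q(e)$ on $Y$.

*Lifting to $M$.* For $d\gg0$, the Enriques–Severi–Zariski lemma gives
$$H^1(M,\mathcal E(e-d))=H^1(M,\mathcal O_M(e-d))=0.$$
Also, the map
$$F:H^2(M,\mathcal O_M(e-2d))\to H^2(M,\mathcal O_M(e-d))$$
is bijective. Indeed, for $d\gg0$ its Serre dual is multiplication by $F$ on sections of twists of $\mathcal Ext^{N-2}_{\mathbb P^N}(\mathcal O_M,\omega_{\mathbb P^N})$. That sheaf is supported on the finite non-Cohen–Macaulay locus, which $Y$ misses.

It follows that $H^1(Y,\mathcal O_Y(e-d))=0$. So $g\sigma$ lifts first to $\mathcal E(e)|_Y$, and then to a section $\beta\in H^0(M,\mathcal E(e))$.

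*Dividing by $g$.* At each $z\in T\cap Y$, the value $\beta(z)$ lies in the twisted conormal line of $Y$. Apply Lemma 6.1 to the fixed space $H^0(M,\mathcal E(e))|_T$, taking $N(z,\Pi)$ to be the twisted conormal line of $\Pi$. It gives $\beta|_T=0$. Then $\beta/g$ is a section of $\mathcal E$ on $M^\circ$ lifting $\sigma$. ∎

We now prove $(\dagger)$ for $\ell=p$. The group $\operatorname{Cl}M$ is an extension of a finitely generated group by a divisible group [Ko1, Theorem 17]. So $\operatorname{Cl}M/p\operatorname{Cl}M$ is finite. After twisting $D$ by a bundle from $M^\circ$, we may assume that $L$ belongs to a fixed finite set of representatives. Choose $d$ and $Y$ so that Lemma 6.2 holds for all of them.

Let $\mathrm{Fr}$ denote the absolute Frobenius. Cartier's theorem [Ka, Theorem 5.1] says that, on a smooth variety over $k$, the functor $D\mapsto(\mathrm{Fr}^*D,\nabla_{\rm can})$ is an equivalence from line bundles to line bundles with a flat connection of zero $p$-curvature.

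By Lemma 6.2, the connection $\nabla_{\rm can}$ on $\mathrm{Fr}^*D\cong L|_{Y^\circ}$ extends to a connection $\nabla$ on $L$. Its curvature lies in $H^0(M^\circ,\Omega^2)$ and restricts to zero on $Y^\circ$. Apply Lemma 6.1 with $T=M^\circ$, taking $N(z,\Pi)$ to be the kernel of restriction to $\Pi$. It shows that the curvature is zero, for $d\gg0$ and general $Y$. The same argument for $H^0(M^\circ,\mathrm{Fr}^*\Omega^1)$ shows that the $p$-curvature is zero.

Hence $(L,\nabla)\cong(\mathrm{Fr}^*L',\nabla_{\rm can})$ for some $L'\in\operatorname{Pic}M^\circ$. Restricting to $Y^\circ$ and using the equivalence again gives $L'|_{Y^\circ}\cong D$. This proves $(\dagger)$.

Only the prime $p$ required a further lower bound on $d$, and we imposed countably many nonempty open conditions on $Y$. Theorem E follows. ∎

## References

- [Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969), 23–58.
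- [BN1] J. Brevik, S. Nollet, *Noether–Lefschetz theorem with base locus*, arXiv:0806.1243.
- [BN2] J. Brevik, S. Nollet, *Srinivas' problem for rational double points*, arXiv:1403.2423.
- [BN3] J. Brevik, S. Nollet, *Grothendieck–Lefschetz theorem with base locus*, arXiv:1601.05846.
- [BN4] J. Brevik, S. Nollet, *Geometric divisors in normal local domains*, arXiv:1606.01977.
- [De] P. Deligne, *Théorèmes de finitude en cohomologie $\ell$-adique*, in SGA 4½, Lecture Notes in Math. 569, Springer, 1977.
- [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. École Norm. Sup. 6 (1973), 553–603.
- [FOV] H. Flenner, L. O'Carroll, W. Vogel, *Joins and Intersections*, Springer, 1999.
- [He] R. Heitmann, *Characterization of completions of unique factorization domains*, Trans. Amer. Math. Soc. 337 (1993), 379–387.
- [Ji] L. Ji, *The Noether–Lefschetz theorem in arbitrary characteristic*, arXiv:2107.12962.
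- [Jo] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.
- [Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970), 175–232.
- [Ko1] J. Kollár, *Mumford divisors*, arXiv:1803.07596.
- [Ko2] J. Kollár, *Relative MMP without $\mathbb Q$-factoriality*, arXiv:2012.05327.
- [PS] A. J. Parameswaran, V. Srinivas, *A variant of the Noether–Lefschetz theorem: some new results on unique factorisation domains*, J. Algebraic Geom. 3 (1994), 81–115.
- [PvS] A. J. Parameswaran, D. van Straten, *Algebraizations with minimal class group*, Internat. J. Math. 4 (1993), 989–996.
- [RS1] G. V. Ravindra, V. Srinivas, *The Grothendieck–Lefschetz theorem for normal projective varieties*, J. Algebraic Geom. 15 (2006), 563–590.
- [RS2] G. V. Ravindra, V. Srinivas, *The Noether–Lefschetz theorem for the divisor class group*, J. Algebra 322 (2009), 3373–3391.
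- [Sr] V. Srinivas, *Some geometric methods in commutative algebra*, Adv. Stud. Pure Math. 33 (2002), 231–276.
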